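\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}

\title{Sharp spectral gap and polynomial-time sampling for the matrix Bingham and von Mises distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Fokker-Planck operators whose equilibria are the matrix Bingham distributions on real Grassmannians and the matrix von Mises distributions on rotation groups. We prove that their spectral gaps are at least $4$ and $1$ respectively, in every dimension and for every parameter matrix. Both constants are optimal. As a consequence, the Gibbs sampler for the real Bingham distribution converges in polynomial time, and the exponential mechanism for private principal component analysis can be implemented efficiently in any rank. Efficient samplers were known in rank one and over the complex numbers. The proof lifts an arbitrary function to an equivariant vector-valued map, by restricting it to the coordinate circles of all maximal tori. Equivariance produces a coercive term, while the drift cancels in a M\"obius-invariant norm. The sharp gap extends to all symmetric $R$-spaces.
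\end{abstract}

\medskip\noindent
{\bf Key words:} Fokker-Planck operator, Poincar\'e inequality, Bingham distribution, von Mises distribution, Gibbs sampler, differential privacy, equivariant map, maximal torus.

\medskip\noindent
{\bf AMS Subject classification:} 35Q84, 53C35, 58J50, 60J22, 60J60, 62H11, 68W20.

\section{Introduction}

This paper deals with the probability densities proportional to $\exp(\frac12\Tr(J^Tx))$, where $J$ is a given $n\times n$ matrix and $x$ is either a real orthogonal projector of rank $k$ or a rotation. These are the matrix Bingham and von Mises (or Fisher) distributions \cite{Chikuse}. We determine the best lower bound on the spectral gap of the associated Fokker-Planck operator that holds for all $J$. It depends neither on $n$ nor on $k$. We deduce that these distributions can be sampled in time polynomial in $n$ and $\|J\|$. For the Bingham distribution, this was known when $k=1$ \cite{GLLR,KT} and for complex projectors \cite{LMV}. To our knowledge, the real case of arbitrary rank was open.

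The difficulty is that the potential is not convex. It may have exponentially many critical points, which may be arbitrarily close to degenerate. Our proof has a step resembling the method by which Degond and Frouvelle \cite{DF} determined the generalized collision invariants of a model of swarming rigid bodies. They collect these invariants in one vector-valued map on $\SO_n$, which is equivariant under conjugation, and reduce it to the maximal torus. Equivariance converts the derivatives along the orbits into terms of order zero. These terms alone make the weighted Dirichlet form coercive, whatever the concentration of the weight \cite[Section 6.3]{DF}. That argument needs a symmetric weight and an equivariant unknown, and here we have neither. We create the equivariance by replacing a function with the family of its restrictions to certain circles. Each restriction is measured in the $H^{1/2}$ seminorm, and the weight then drops out of a maximum principle.

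The sampling question comes from differential privacy. For principal component analysis, the exponential mechanism of \cite{MT} outputs a sample of the real Bingham distribution. Chaudhuri, Sarwate and Sinha \cite{CSS} implemented it with Hoff's Gibbs sampler \cite{Hoff} and left the convergence time of the chain open. Kapralov and Talwar \cite{KT} gave an efficient sampler in rank one and iterated it, which produces a different distribution in higher rank. Rejection samplers in rank one are studied in \cite{GLLR,KGM}. Leake, McSwiggen and Vishnoi \cite{LMV} solved the problem for all unitary orbits of Hermitian matrices, using the log-concavity of the law of the Gelfand-Tsetlin pattern. For real symmetric matrices this law is not log-concave.

As for the spectral gap, the Bakry-\'Emery criterion applies when $\|J\|$ is less than a constant times $n$, and the Holley-Stroock argument loses a factor exponential in $\|J\|$ (see \cite{BGL}). Low-temperature estimates such as those of \cite{LE} depend on the non-degeneracy of the critical points. Bounds uniform in the parameter are known for the von Mises distribution on spheres \cite{ZQM}. The cancellation that we use on each circle is also known. It appears for the Smoluchowski equation in \cite{CTV}, and Frouvelle and Liu \cite{FL} extended it to spheres. What is new here is the passage from spheres to spaces of arbitrary rank.

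Section \ref{sec:model} introduces the distributions and the dynamics, and Section \ref{sec:results} states the results. The circles are constructed from the maximal torus in Section \ref{sec:torus}. The equivariant lift is studied in Section \ref{sec:lift}. Section \ref{sec:gap} completes the proofs for the diffusion and Section \ref{sec:sampling} those for the samplers. Section \ref{sec:conclusion} indicates what remains open. In Appendix \ref{app}, root systems replace the matrix computations, which gives the sharp gap on every symmetric $R$-space.

\section{Distributions and dynamics}
\label{sec:model}

\subsection{Preliminaries: Grassmannians and rotation groups}

Let $n\ge2$. Real $n\times n$ matrices carry the inner product $A\cdot B=\frac12\Tr(A^TB)$, and $\|A\|$ is the operator norm. With $(e_i)$ the canonical basis of $\R^n$, the matrices $F_{ij}=e_ie_j^T-e_je_i^T$, $i<j$, form an orthonormal basis of $\mathfrak{so}_n$. We treat two manifolds $\X$ at once. Each comes with a transitive group $\G$ of isometries, a base point $o$, a dimension $N$, a rank $r$, a number $\omega$ and commuting matrices $T_1,\dots,T_r\in\mathfrak{so}_n$.
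\begin{itemize}
\item {\bf Case (G).} $\X$ is the set of orthogonal projectors of rank $k$, with $1\le k\le n-1$. The group $\G=\SO_n$ acts by $g(x)=gxg^T$, and
$$o=\diag(I_k,0),\quad N=k(n-k),\quad r=\min(k,n-k),\quad \omega=2,\quad T_j=F_{j,k+j}.$$
\item {\bf Case (R).} $\X=\SO_n$. The group $\G=\SO_n\times\SO_n$ acts by $(g,g')(x)=gxg'^T$, and
$$o=I_n,\quad N=n(n-1)/2,\quad r=\lfloor n/2\rfloor,\quad \omega=1,\quad T_j=F_{2j-1,2j}.$$
We identify $\SO_n$ with the first factor of $\G$.
\end{itemize}
We give $\X$ the induced Riemannian metric, with distance $d$. The invariant probability measures on $\X$ and $\G$ are written $dx$ and $d\gamma$. In both cases $\X$ is a connected compact symmetric space, so its Ricci curvature is nonnegative. Its unit speed geodesics have the form $s\mapsto e^{sY}(x)$ with $Y\in\mathfrak{so}_n$ and $Y\cdot Y=1$. Its Laplacian is
\begin{equation}
\Delta f(x)=\sum_{i<j}\frac{d^2}{ds^2}f\big(e^{sF_{ij}}(x)\big)\Big|_{s=0}.
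\label{eq:lap}
\end{equation}
Indeed, the right-hand side does not depend on the orthonormal basis of $\mathfrak{so}_n$, so it commutes with $\G$. At $x=o$, the nonconstant curves in \eqref{eq:lap} are geodesics whose velocities form an orthonormal basis.

Finally, we set
$$\sigma_\theta=e^{\theta T_1/\omega}\in\G,\qquad c(\theta)=\sigma_\theta(o).$$
The curve $c$ is $2\pi$-periodic and has speed $1/\omega$. The curves $\gamma\circ c$, $\gamma\in\G$, will be called \emph{circles}.

\subsection{The Fokker-Planck operator}

Let $J$ be a real $n\times n$ matrix, symmetric in Case (G), and let $a$ be any number with $a\ge\|J\|$. Define
$$H(x)=J\cdot x,\qquad M=\frac{e^{H}}{\int_\X e^H\,dx},\qquad d\mu=M\,dx .$$
The operator
$$Lf=M^{-1}\nabla\cdot(M\nabla f)=\Delta f+\nabla H\cdot\nabla f$$
is self-adjoint in $L^2(\mu)$ and generates the Langevin diffusion. We denote its semigroup by $P_t=e^{tL}$. The spectral gap $\lambda(J)$ is the smallest positive eigenvalue of $-L$. Equivalently, it is the largest constant such that
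\begin{equation}
\lambda(J)\,\Var_\mu(f)\le\int_\X|\nabla f|^2\,d\mu,\qquad\forall f\in C^\infty(\X).
\label{eq:poincare}
\end{equation}
The gradient of $H$ is the tangential projection of $J$. With $x^\perp=I_n-x$, it reads
\begin{equation}
\nabla H(x)=x^\perp Jx+xJx^\perp\ \text{ in Case (G)},\qquad
\nabla H(x)=\tfrac12(J-xJ^Tx)\ \text{ in Case (R)}.
\label{eq:grad}
\end{equation}

\subsection{The Gibbs samplers and statement of the problem}
\label{sec:gibbs}

\begin{definition}
Let $\K$ be a closed subgroup of $\G$ containing all the $\sigma_\theta$. From a point $x$, the $\K$-sampler first draws $\gamma$ uniformly in $\{\gamma\in\G \mid \gamma(o)=x\}$. It then draws $\kappa\in\K$ with density proportional to $M(\gamma\kappa(o))$ with respect to the Haar measure, and moves to $\gamma\kappa(o)$.
\end{definition}

Two choices of $\K$ are of interest.
\begin{itemize}
\item $\K=\{\sigma_\theta\}$ gives the \emph{circle sampler}, which resamples $x$ on a random circle through it. In Case (G), one draws uniform unit vectors $u$ in the range of $x$ and $w$ in its kernel, and replaces $u$ by $\cos(\theta/2)u+\sin(\theta/2)w$. In Case (R), one multiplies $x$ by a rotation of angle $\theta$ in a uniform random plane. The angle $\theta$ has a von Mises law on $\R/2\pi\mathbb Z$, which can be sampled in bounded expected time \cite{BF}. One step costs $O(n^2)$ operations.
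\item In Case (G), let $\K$ be the subgroup fixing $e_2,\dots,e_k$. The sampler draws a uniform orthonormal basis of the range of $x$ and resamples one of its vectors conditionally on the others. This is the column update of \cite{Hoff} used in \cite{CSS}, with the basis refreshed before each update.
\end{itemize}
Running times refer to exact real arithmetic, with unit cost for elementary functions and for uniform or Gaussian random numbers. The problem is to bound the convergence times of the diffusion and of these samplers with no assumption on the spectrum of $J$.

\section{Spectral gap (I): main results and first estimates}
\label{sec:results}

\subsection{Statement of the results}

\begin{theorem}
For every $n$, $k$ and $J$, we have $\lambda(J)\ge4$ in Case (G) and $\lambda(J)\ge1$ in Case (R). These bounds are optimal for each $n$ and $k$, that is,
$$\inf_J\lambda(J)=\omega^2 .$$
\label{thm:gap}
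\end{theorem}

The proof also controls the diffusion from the worst initial point. The mixing time is at most logarithmic in the rank and in $\|J\|$.

\begin{theorem}
For all $x\in\X$, all Borel sets $B\subset\X$ and all $t\ge1$,
$$|P_t\mathbf 1_B(x)-\mu(B)|\le5r\sqrt{1+a}\;e^{-\omega^2(t-1)/2}.$$
\label{thm:mix}
\end{theorem}

The next two statements answer the sampling question.

\begin{theorem}
Let $\tau=80(1+a^2)r^3N$. Every $\K$-sampler is reversible with respect to $\mu$, and has nonnegative spectrum and spectral gap at least $1/\tau$. If it starts from the uniform distribution, its density $\rho_s$ after $s$ steps satisfies
\begin{equation}
\int_\X|\rho_s-M|\,dx\le e^{2ar-s/\tau}.
\label{eq:tv}
\end{equation}
\label{thm:gibbs}
\end{theorem}

\begin{corollary}
Consider Case (G) and let $0<\varepsilon\le1$.

(i) In expected time polynomial in $n$, $a$ and $\log(1/\varepsilon)$, one can draw a projector whose density $\rho$ satisfies $e^{-\varepsilon}M\le\rho\le e^{\varepsilon}M$ everywhere.

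(ii) Let $z_1,\dots,z_m$ be records in the unit ball of $\R^n$ and let $S=\sum_iz_iz_i^T$. There is an $\varepsilon$-differentially private algorithm, with expected time polynomial in $n$, $m$ and $\log(1/\varepsilon)$, whose output density is within a factor $e^{\pm\varepsilon/4}$ of the density proportional to $\exp(\frac\varepsilon4\Tr(Sx))$.
\label{cor:dp}
\end{corollary}

Here $\varepsilon$-differential privacy means that replacing one record changes the probability of every set of outputs by a factor at most $e^\varepsilon$.

\begin{remark}
(i) The von Mises distribution on the Stiefel manifold of $k$-frames, $k<n$, is the law of the first $k$ columns in Case (R) when the other columns of $J$ vanish. Hence it can also be sampled in polynomial time.

(ii) Appendix \ref{app} extends Theorem \ref{thm:gap} to other spaces. For instance, the sharp constant is $8$ for complex Grassmannians and $16$ for quaternionic ones, with the inner product $\frac12\mathrm{Re}\,\Tr(A^*B)$.
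\end{remark}

\subsection{Short-time estimates}

Let $p_h(x,y)$ be the kernel of $e^{h\Delta}$ with respect to $dy$. The following bounds are standard consequences of the curvature. They are not needed for Theorem \ref{thm:gap}.

\begin{lemma}
Let $f\in C^\infty(\X)$.

(i) For $h>0$, we have $|\nabla e^{h\Delta}f(x)|^2\le\frac1{2h}\int(f(y)-f(x))^2p_h(x,y)\,dy$.

(ii) If $0\le f\le1$ and $t\ge1$, then $|\nabla P_tf|^2\le1+a$.

(iii) If $h^{-1}=8(1+a^2)rN$, then $\int e^{a\sqrt r\,d(o,y)}p_h(o,y)\,dy\le2$.
\label{lem:heat}
\end{lemma}

\begin{proof}
If $\mathrm{Ric}-\nabla^2H\ge-b$, then \cite[Theorem 4.7.2]{BGL}
\begin{equation}
\frac{1-e^{-2bt}}{b}\,|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2,
\label{eq:reverse}
\end{equation}
where the prefactor is $2t$ if $b=0$. Taking $J=0$ gives (i).

Along a unit speed geodesic, the second derivative of $H$ is $J\cdot[Y,[Y,x]]$ in Case (G) and $J\cdot(Y^2x)$ in Case (R). Since $\Tr(Y^TY)=2$, its absolute value is at most $4a$. So \eqref{eq:reverse} holds with $b=4a$. For $t\ge1$ the prefactor is at least $2/(1+8a)$. The right-hand side is at most $1/4$, and (ii) follows.

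Since the Ricci curvature is nonnegative, the radial comparison theorem \cite[Section 3.5]{Hsu} applies. Under $p_h(o,y)\,dy$, the distance $d(o,y)$ is stochastically dominated by $\sqrt{2h}\,|Z|$, where $Z$ is a standard Gaussian vector of $\R^N$. Now
$$a\sqrt{2hr}\,|Z|\le2ha^2rN+\frac{|Z|^2}{4N}\le\frac14+\frac{|Z|^2}{4N},$$
and $\mathbb E\,e^{|Z|^2/(4N)}=(1-\frac1{2N})^{-N/2}\le\sqrt2$. As $\sqrt2\,e^{1/4}<2$, we obtain (iii).
\end{proof}

\section{Maximal torus and circles}
\label{sec:torus}

The points $o_\Theta=\exp(\sum_j\theta_jT_j)(o)$, $\Theta\in\R^r$, form a maximal torus of $\X$. Every $y\in\X$ can be written
\begin{equation}
y=\gamma_0(o_\Theta),\quad\text{with}\quad\gamma_0(o)=o,\quad|\theta_j|\le\pi/\omega,\quad|\Theta|=d(o,y).
\label{eq:polar}
\end{equation}
In Case (R), this is the block diagonal form of a rotation. In Case (G), the $|\theta_j|$ are the principal angles between the ranges of $o$ and $y$. The coordinate curves of the torus are circles, which has the following consequence.

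\begin{lemma}
Let $y$ and $\Theta$ be as in \eqref{eq:polar}. There are points $y_0=o,y_1,\dots,y_r=y$ and elements $\gamma_1,\dots,\gamma_r$ of $\G$ such that
\begin{equation}
y_{j-1}=\gamma_j(o),\qquad y_j=\gamma_j\sigma_{\omega\theta_j}(o).
\label{eq:chain}
\end{equation}
For all $j$ and all $\gamma\in\G$, they satisfy
\begin{equation}
|H(\gamma(y_j))-H(\gamma(o))|\le a\sqrt r\,d(o,y).
\label{eq:Hvar}
\end{equation}
In particular, any two points of $\X$ are joined by a chain of $r$ circles, and $M\ge e^{-4ar}$.
\label{lem:chain}
\end{lemma}

\begin{proof}
There is an element $w_j\in\G$ with $w_j(o)=o$ and $w_je^{\theta T_1}w_j^{-1}=e^{\theta T_j}$. It represents an element of the Weyl group. We take $w_1$ equal to the identity. For $j>1$, we take the conjugation by the even permutation $(1\ j)(k+1\ \,k+j)$ in Case (G), and by $(1\ \,2j-1)(2\ \,2j)$ in Case (R). Then \eqref{eq:chain} holds with
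$$\gamma_j=\gamma_0\exp\Big(\sum_{i<j}\theta_iT_i\Big)w_j,\qquad y_j=\gamma_0\exp\Big(\sum_{i\le j}\theta_iT_i\Big)(o).$$
For any $\gamma\in\G$, the velocity of $\theta\mapsto\gamma e^{\theta T_1}(o)$ has trace norm $2$. So $H$ is $a$-Lipschitz in $\theta$ along this curve, and \eqref{eq:Hvar} follows from $\sum_j|\theta_j|\le\sqrt r\,|\Theta|$. The oscillation of $H$ is therefore at most $\pi ar$, which gives the bound on $M$.
\end{proof}

The drift moves each circle to another circle and reparametrizes it by a M\"obius map. We only need the infinitesimal form of this property.

\begin{lemma}
For every $\gamma\in\G$, there are an element $\zeta$ of the Lie algebra of $\G$ and a function $v\in\mathrm{Span}\{\cos\theta,\sin\theta\}$ such that
\begin{equation}
\nabla H\big(\gamma(c(\theta))\big)=\frac d{ds}\,\gamma e^{s\zeta}(c(\theta))\Big|_{s=0}+v(\theta)\,\frac d{d\theta}\gamma(c(\theta)),\qquad\forall\theta\in\R.
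\label{eq:drift}
\end{equation}
\label{lem:drift}
\end{lemma}

\begin{proof}
The map $\gamma$ is an isometry, and $H\circ\gamma$ has the same form as $H$ with another matrix $J$. So we may suppose that $\gamma$ is the identity.

\smallskip\noindent
{\bf Case (G).} We use blocks adapted to $\R^n=E_1\oplus E_2\oplus E_3$, where $E_1$ is spanned by $e_2,\dots,e_k$, the plane $E_2$ by $e_1,e_{k+1}$, and $E_3$ by the remaining basis vectors. Then $c=\diag(I,p,0)$, where $p=p(\theta)$ is a projector of rank one on $E_2$. Let $\Omega$ be the antisymmetric matrix with zero diagonal blocks whose blocks below the diagonal are those of $J$. Since $J-\Omega$ is block upper triangular,
$$c^\perp(J-\Omega)c=\diag(0,p^\perp J_{22}\,p,0).$$
We add this identity to its transpose and use \eqref{eq:grad}. This gives
$$\nabla H(c)=[\Omega,c]+\diag(0,\;p^\perp J_{22}\,p+pJ_{22}\,p^\perp,\;0).$$
We take $\zeta=\Omega$.

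\smallskip\noindent
{\bf Case (R).} With blocks of sizes $2$ and $n-2$, we have $c=\diag(R,I)$, where $R=R(\theta)\in\SO_2$. By \eqref{eq:grad},
$$2\nabla H(c)=\begin{pmatrix}J_{11}-RJ_{11}^TR&J_{12}-RJ_{21}^T\\J_{21}-J_{12}^TR&J_{22}-J_{22}^T\end{pmatrix}=\Omega c+c\,\Omega'+\diag(J_{11}-RJ_{11}^TR,\;0),$$
with the antisymmetric matrices
$$\Omega=\begin{pmatrix}0&J_{12}\\-J_{12}^T&J_{22}-J_{22}^T\end{pmatrix},\qquad\Omega'=\begin{pmatrix}0&-J_{21}^T\\J_{21}&0\end{pmatrix}.$$
We take $\zeta=(\Omega/2,-\Omega'/2)$.

\smallskip
In both cases $\zeta$ does not depend on $\theta$. The block diagonal remainder is a multiple of $c'(\theta)$, and the term produced by $\zeta$ is orthogonal to $c'(\theta)$. Hence \eqref{eq:drift} holds with $v=\omega^2(H\circ c)'$. The entries of $c(\theta)$ are affine functions of $(\cos\theta,\sin\theta)$, so $v$ has the required form.
\end{proof}

\section{The equivariant lift}
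\label{sec:lift}

\subsection{Definition and first properties}

Let $V$ be the space of smooth real $2\pi$-periodic functions. Writing $\varphi=\sum_{\ell\in\mathbb Z}\varphi_\ell e^{i\ell\theta}$, we equip $V$ with the $H^{1/2}$ form
$$q(\varphi,\psi)=\sum_{\ell\in\mathbb Z}|\ell|\,\varphi_\ell\overline{\psi_\ell},\qquad q(\varphi)=q(\varphi,\varphi).$$
Note that $q(\varphi)=0$ only if $\varphi$ is constant. The second statement below is the cancellation of \cite{CTV,FL}.

\begin{lemma}
For $\varphi\in V$ and $v\in\mathrm{Span}\{\cos\theta,\sin\theta\}$, we have
$$q(\varphi')\ge q(\varphi),\qquad q(v\varphi',\varphi)=0 .$$
\label{lem:q}
\end{lemma}

\begin{proof}
The inequality follows from $|\ell|^3\ge|\ell|$. Write $v=ze^{i\theta}+\bar ze^{-i\theta}$. The $\ell$-th Fourier coefficient of $v\varphi'$ is $iz(\ell-1)\varphi_{\ell-1}+i\bar z(\ell+1)\varphi_{\ell+1}$. After a shift of index,
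$$q(v\varphi',\varphi)=2\,\mathrm{Re}\sum_{\ell\ge1}i\,\ell(\ell+1)\big(z\varphi_\ell\overline{\varphi_{\ell+1}}+\bar z\,\overline{\varphi_\ell}\varphi_{\ell+1}\big).$$
Every term of the sum is purely imaginary.
\end{proof}

\begin{definition}
The lift of $f\in C^\infty(\X)$ is the map $\Phi_f:\G\to V$ given by
$$\Phi_f(\gamma)(\theta)=f\big(\gamma(c(\theta))\big).$$
We set $e_f(\gamma)=q(\Phi_f(\gamma))$ and $\mathcal N(f)=\max_\G e_f$.
\end{definition}

The function $e_f$ is smooth. By Lemma \ref{lem:chain}, $\mathcal N(f)=0$ only if $f$ is constant. Whatever $f$ is, its lift is equivariant:
\begin{equation}
\Phi_f(\gamma\sigma_s)(\theta)=\Phi_f(\gamma)(\theta+s).
\label{eq:equiv}
\end{equation}
Following the notation of \cite{DF}, we write $\varrho(Y)\Phi(\gamma)=\frac d{ds}\Phi(\gamma e^{sY})|_{s=0}$. Differentiating \eqref{eq:equiv}, and applying \eqref{eq:lap} to $f\circ\gamma$, we obtain
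\begin{equation}
\varrho(T_1)\Phi_f=\omega\,\partial_\theta\Phi_f,\qquad\Phi_{\Delta f}=\sum_{i<j}\varrho(F_{ij})^2\Phi_f .
\label{eq:liftid}
\end{equation}
The first identity expresses a derivative of $\Phi_f$ on $\G$ through the value of $\Phi_f$ at the same point. It is the source of the coercivity.

\subsection{Maximum principle}

\begin{proposition}
If $e_f$ attains its maximum at $\gamma$, then
$$q\big(\Phi_{Lf}(\gamma),\Phi_f(\gamma)\big)\le-\omega^2e_f(\gamma).$$
\label{prop:max}
\end{proposition}

\begin{proof}
All quantities are evaluated at $\gamma$. By \eqref{eq:liftid},
$$q(\Phi_{\Delta f},\Phi_f)=\frac12\sum_{i<j}\varrho(F_{ij})^2e_f-\sum_{i<j}q\big(\varrho(F_{ij})\Phi_f\big).$$
The first sum is nonpositive at a maximum. In the second one, we keep only the term $F_{ij}=T_1$. With \eqref{eq:liftid} and Lemma \ref{lem:q}, this yields
\begin{equation}
q(\Phi_{\Delta f},\Phi_f)\le-\omega^2q(\partial_\theta\Phi_f)\le-\omega^2e_f .
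\label{eq:diff}
\end{equation}
Next, let $\zeta$ and $v$ be given by Lemma \ref{lem:drift} at the point $\gamma$. Then $\Phi_{\nabla H\cdot\nabla f}=\varrho(\zeta)\Phi_f+v\,\partial_\theta\Phi_f$ at this point, so that
\begin{equation}
q(\Phi_{\nabla H\cdot\nabla f},\Phi_f)=\tfrac12\varrho(\zeta)e_f+q(v\,\partial_\theta\Phi_f,\Phi_f)=0 .
\label{eq:transport}
\end{equation}
Indeed, the first term vanishes at a maximum and the second one by Lemma \ref{lem:q}. Adding \eqref{eq:diff} and \eqref{eq:transport} gives the result.
\end{proof}

\begin{corollary}
For all $f\in C^\infty(\X)$ and $t\ge0$, we have $\mathcal N(P_tf)\le e^{-2\omega^2t}\mathcal N(f)$.
\label{cor:contract}
\end{corollary}

\begin{proof}
The function $w(t,\gamma)=e^{2\omega^2t}e_{P_tf}(\gamma)$ is smooth. By Proposition \ref{prop:max}, $\partial_tw(t,\gamma)\le0$ whenever $\gamma$ maximizes $w(t,\cdot)$. Let $\delta>0$. If $w-\delta t$ attained its maximum over $[0,t_0]\times\G$ at a positive time, we would have $\partial_tw\ge\delta$ there, which is impossible. Hence $w-\delta t\le\mathcal N(f)$, and we let $\delta\to0$.
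\end{proof}

\section{Spectral gap (II): end of the proofs}
\label{sec:gap}

\subsection{Proof of Theorem \ref{thm:gap}}
\label{sec:sharp}

Let $f$ be a real eigenfunction with $Lf=-\lambda(J)f$. It is smooth and nonconstant, so $\mathcal N(f)>0$. Proposition \ref{prop:max} reads $-\lambda(J)\mathcal N(f)\le-\omega^2\mathcal N(f)$. Thus $\lambda(J)\ge\omega^2$.

To prove optimality, we use the blocks of the proof of Lemma \ref{lem:drift}. Let $J_0=\diag(I,0,-I)$ in Case (G) and $J_0=\diag(0,I)$ in Case (R). The function $J_0\cdot x$ is invariant under the $\sigma_\theta$, and its set of maximum points is the image of $c$. Therefore, when $J=tJ_0$ and $t\to\infty$, the measure $\mu$ converges weakly to the uniform measure on this circle.

Let $f(x)=J_1\cdot x$, where $J_1=e_1e_1^T-e_{k+1}e_{k+1}^T$ in Case (G) and $J_1=e_1e_1^T+e_2e_2^T$ in Case (R). Then $f\circ c$ is a nonzero multiple of $\cos\theta$. For the matrix $J_1$, the proof of Lemma \ref{lem:drift} gives $\zeta=0$. So $\nabla f$ is tangent to $c$, and $|\nabla f|^2\circ c=\omega^2((f\circ c)')^2$. Consequently, $\int|\nabla f|^2d\mu/\Var_\mu(f)$ tends to $\omega^2$. By \eqref{eq:poincare}, so does $\lambda(tJ_0)$. \qed

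\subsection{Proof of Theorem \ref{thm:mix}}

Let $f$ be smooth with $0\le f\le1$. Fix $t\ge1$ and $\gamma\in\G$, and put $\varphi=\Phi_{P_tf}(\gamma)$. Circles have speed at most $1$, so Lemma \ref{lem:heat} (ii) gives
$$\sum_\ell\ell^2|\varphi_\ell|^2\le1+a .$$
For $t=1$, this shows that $\mathcal N(P_1f)\le1+a$. Corollary \ref{cor:contract} then gives $q(\varphi)\le(1+a)e^{-2\omega^2(t-1)}$. By two applications of the Cauchy-Schwarz inequality, the oscillation of $\varphi$ is at most
$$2\sum_{\ell\ne0}|\varphi_\ell|\le2\Big(\sum_{\ell\ne0}|\ell|^{-3/2}\Big)^{1/2}q(\varphi)^{1/4}\Big(\sum_\ell\ell^2|\varphi_\ell|^2\Big)^{1/4}\le5\sqrt{1+a}\;e^{-\omega^2(t-1)/2}.$$
By Lemma \ref{lem:chain}, the oscillation of $P_tf$ on $\X$ is at most $r$ times this bound. Since $\int P_tf\,d\mu=\int f\,d\mu$, the same bound holds for $|P_tf(x)-\int f\,d\mu|$. Smooth test functions determine the total variation distance, so the proof is complete. \qed

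\section{Convergence of the samplers}
\label{sec:sampling}

\subsection{Proof of Theorem \ref{thm:gibbs}}

Let $d\nu=M(\gamma(o))\,d\gamma$. The map $\iota f(\gamma)=f(\gamma(o))$ is an isometry of $L^2(\mu)$ into $L^2(\nu)$. Let $\Pi$ be the orthogonal projection of $L^2(\nu)$ onto the right $\K$-invariant functions. The transition operator of the $\K$-sampler is $\mathcal T=\iota^*\Pi\iota$. It is therefore self-adjoint, it satisfies $0\le\mathcal T\le1$, and its Dirichlet form is
$$\mathcal E(f)=\langle f,(1-\mathcal T)f\rangle_{L^2(\mu)}=\int_\G\big(f(\gamma(o))-\bar f(\gamma)\big)^2M(\gamma(o))\,d\gamma,\qquad\bar f=\Pi\iota f .$$
We must show that $\Var_\mu(f)\le\tau\mathcal E(f)$, and we may take $f$ smooth. We pass from one circle to the torus, and then regularize by the heat flow, in the spirit of \cite{Ledoux}.

\medskip\noindent
{\bf Step 1: one circle.} For $\theta\in\R$, let
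$$D(\theta)=\int_\G\big(f(\gamma(o))-f(\gamma\sigma_\theta(o))\big)^2\min\big\{M(\gamma(o)),M(\gamma\sigma_\theta(o))\big\}\,d\gamma .$$
Since $\bar f(\gamma\sigma_\theta)=\bar f(\gamma)$, the square is at most
$$2\big(f(\gamma(o))-\bar f(\gamma)\big)^2+2\big(f(\gamma\sigma_\theta(o))-\bar f(\gamma\sigma_\theta)\big)^2 .$$
By the right invariance of $d\gamma$, we get $D(\theta)\le4\mathcal E(f)$.

\medskip\noindent
{\bf Step 2: the torus.} Fix $y\in\X$ and write $f(\gamma(y))-f(\gamma(o))$ as the sum of the $r$ increments along the chain of Lemma \ref{lem:chain}. By \eqref{eq:Hvar}, we have $M(\gamma(o))\le e^{a\sqrt r\,d(o,y)}M(\gamma(y_j))$ for every $j$. We apply the Cauchy-Schwarz inequality and take $\gamma\gamma_j$ as the new variable in the $j$-th term. This gives
$$\int_\G\big(f(\gamma(y))-f(\gamma(o))\big)^2M(\gamma(o))\,d\gamma\le r\,e^{a\sqrt r\,d(o,y)}\sum_{j=1}^rD(\omega\theta_j)\le4r^2e^{a\sqrt r\,d(o,y)}\mathcal E(f).$$
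Choose $h$ as in Lemma \ref{lem:heat} (iii) and integrate against $p_h(o,y)\,dy$. Since $p_h$ is $\G$-invariant,
\begin{equation}
\mathcal I:=\iint(f(y)-f(x))^2p_h(x,y)\,dy\,d\mu(x)\le8r^2\mathcal E(f).
\label{eq:I}
\end{equation}

\medskip\noindent
{\bf Step 3: regularization.} Let $u=e^{h\Delta}f$. Jensen's inequality gives $\|f-u\|^2_{L^2(\mu)}\le\mathcal I$. Theorem \ref{thm:gap} and Lemma \ref{lem:heat} (i) give $\Var_\mu(u)\le\int|\nabla u|^2d\mu\le\mathcal I/(2h)$. With \eqref{eq:I}, we conclude that
$$\Var_\mu(f)\le(2+h^{-1})\,\mathcal I\le10(1+a^2)rN\,\mathcal I\le\tau\,\mathcal E(f).$$

Finally, $\rho_s/M=\mathcal T^s(1/M)$ by reversibility, and $\|1/M\|_{L^2(\mu)}\le e^{2ar}$ by Lemma \ref{lem:chain}. Hence $\|\rho_s/M-1\|_{L^2(\mu)}\le e^{2ar-s/\tau}$, which implies \eqref{eq:tv}. \qed

\subsection{Proof of Corollary \ref{cor:dp}}

(i) We turn \eqref{eq:tv} into a pointwise bound by one small random perturbation. This device is used for convex bodies in \cite{HT,MV}. Let $\eta=\varepsilon/(2\sqrt r(1+a))$. Start from the projector onto the span of $k$ independent standard Gaussian vectors, which is uniform, and run $s$ steps of the circle sampler to reach a point $x$. Draw a linear map $Z$ from the range of $x$ to its kernel, uniformly in the ball $\Tr(Z^TZ)\le\eta^2$. The output is the projector $y$ onto the graph of $Z$.

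Let $b(x,y)$ be the density of this last move with respect to $dy$. It is $\G$-invariant, so $\int b(x,y)\,dx=1$. The principal angles between $x$ and $y$ are the arctangents of the singular values of $Z$, so $d(x,y)\le\eta$. By \eqref{eq:Hvar},
\begin{equation}
e^{-\varepsilon/2}M(y)\le\int_\X M(x)\,b(x,y)\,dx\le e^{\varepsilon/2}M(y).
\label{eq:smooth}
\end{equation}
In the coordinates $Z$, the Riemannian volume is $\det(I+Z^TZ)^{-n/2}dZ$. On our ball, its density is at least $e^{-n\eta^2/2}\ge e^{-N}$. The diameter of $\X$ is at most $\pi\sqrt r/2$. By Bishop's inequality, the volume of $\X$ is at most that of the Euclidean ball of this radius in $\R^N$. It follows that
$$b\le e^N\big(\pi\sqrt r/(2\eta)\big)^N\le(5\sqrt r/\eta)^N .$$
The output density is $\rho(y)=\int\rho_s(x)b(x,y)\,dx$. Using \eqref{eq:tv} and $M\ge e^{-4ar}$, we find
$$\Big|\rho(y)-\int_\X M(x)\,b(x,y)\,dx\Big|\le(5\sqrt r/\eta)^Ne^{6ar-s/\tau}M(y)\le\frac\varepsilon6M(y),$$
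provided that
$$s\ge\tau\Big(6ar+N\log\frac{10r(1+a)}\varepsilon+\log\frac6\varepsilon\Big).$$
For $\varepsilon\le1$, we have $\varepsilon/6\le e^{-\varepsilon/2}-e^{-\varepsilon}\le e^\varepsilon-e^{\varepsilon/2}$. Together with \eqref{eq:smooth}, this proves (i).

(ii) Apply (i) with $J=\varepsilon S/2$, $a=\varepsilon m/2$ and accuracy $\varepsilon/4$. Replacing one record changes $\Tr(Sx)$ by at most $1$. So it changes $H$ by at most $\varepsilon/4$, $\log M$ by at most $\varepsilon/2$, and $\log\rho$ by at most $\varepsilon/2+2\,(\varepsilon/4)=\varepsilon$. \qed

\section{Conclusion}
\label{sec:conclusion}

We have found the optimal uniform spectral gap of the matrix Bingham and von Mises distributions, and shown that their Gibbs samplers converge in polynomial time. The slowest relaxation is approached when the distribution spreads uniformly over a single circle.

Two questions remain. The running times are polynomial in $\|J\|$, which suffices for private principal component analysis, but we have not obtained bounds polynomial in $\log\|J\|$. Also, we do not treat the general real Harish-Chandra-Itzykson-Zuber density $\exp(\Tr(JgBg^T))$ when both symmetric matrices $J$ and $B$ have three or more distinct eigenvalues. The corresponding flag manifolds are not symmetric $R$-spaces, and Lemma \ref{lem:drift} is not available for them.

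\appendix
\section{Extension to symmetric $R$-spaces}
\label{app}

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition of a noncompact real simple Lie algebra, with involution $\vartheta$. We use the inner product $Y\cdot Z=-\mathcal B(Y,\vartheta Z)$, where $\mathcal B$ is a positive multiple of the Killing form. Let $K$ be the compact connected subgroup of the adjoint group with Lie algebra $\mathfrak k$. Suppose that $\xi\in\mathfrak p$ is nonzero and that $\mathrm{ad}\,\xi$ has its eigenvalues in $\{-1,0,1\}$. The orbit $\X=\Ad(K)\xi$, with the induced metric, is a symmetric $R$-space \cite{KN}. For $J\in\mathfrak p$, we define $H$, $L$ and $\lambda(J)$ as before.

We use the standard theory of restricted roots \cite[Chapters VI and VII]{Knapp}. Choose a maximal abelian subspace $\mathfrak a\subset\mathfrak p$ containing $\xi$, and positive roots for which $\xi$ is dominant. Roots are identified with vectors of $\mathfrak a$. Exactly one simple root $\alpha$ satisfies $\alpha\cdot\xi=1$, and the others are orthogonal to $\xi$. Note that $2\alpha$ is not a root. We write $\mathfrak g_\beta$ for the root spaces and set $\mathfrak k_\beta=(1+\vartheta)\mathfrak g_\beta$, $\mathfrak p_\beta=(1-\vartheta)\mathfrak g_\beta$ and $m=\dim\mathfrak g_\alpha$.

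\begin{theorem}
We have $\inf_{J\in\mathfrak p}\lambda(J)=m|\alpha|^2$.
\end{theorem}

\begin{proof}
{\bf The spheres.} If $\beta\cdot\xi=1$ and $Y\in\mathfrak g_\beta$, then $[\xi,Y+\vartheta Y]=Y-\vartheta Y$. So the tangent space at $\xi$ is the sum of these $\mathfrak p_\beta$, and the induced metric is the normal homogeneous one. Thus \eqref{eq:lap} holds with an orthonormal basis of $\mathfrak k$.

Let $\mathfrak l=\mathfrak g_0\oplus\mathfrak g_\alpha\oplus\mathfrak g_{-\alpha}$, and let $K_1$ be the connected subgroup of $K$ with Lie algebra $\mathfrak l\cap\mathfrak k$. It is compact and fixes the vectors of $\mathfrak a$ orthogonal to $\alpha$. The orbit $\Sigma=\Ad(K_1)\xi$ is therefore a round $m$-sphere of radius $1/|\alpha|$ in a translate of $\R\alpha\oplus\mathfrak p_\alpha$. The first positive eigenvalue of $-\Delta_\Sigma$ is $m|\alpha|^2$.

\smallskip\noindent
{\bf The drift.} Let $\mathfrak n$ be the sum of the $\mathfrak g_\beta$ with $\beta>0$ and $\beta\ne\alpha$. Write $J=J'+Y-\vartheta Y$ with $J'\in\mathfrak l\cap\mathfrak p$ and $Y\in\mathfrak n$. Then
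\begin{equation}
\nabla H(x)=[x,Y+\vartheta Y]+\nabla_\Sigma(J'\cdot x),\qquad\forall x\in\Sigma .
\label{eq:driftgen}
\end{equation}
At $x=\xi$, this follows from the description of the tangent space. It extends to $\Sigma$ because $K_1$ preserves $\mathfrak n$ and $\mathfrak l$ and commutes with $\vartheta$. Formula \eqref{eq:driftgen} replaces Lemma \ref{lem:drift}.

\smallskip\noindent
{\bf The quadratic form.} Expand $\varphi\in C^\infty(\Sigma)$ in spherical harmonics $\varphi_j$ of degree $j$, and set
$$q(\varphi)=\sum_{j\ge0}q_j\|\varphi_j\|_{L^2}^2,\qquad q_j=j(j+1)\cdots(j+m-1).$$
We claim that $q(\nabla h\cdot\nabla\varphi,\varphi)=0$ for every harmonic $h$ of degree one (compare \cite{FL}). To check it, rescale $\Sigma$ to the unit sphere. The product $h\varphi_j$ has components of degrees $j\pm1$ only, and $2\nabla h\cdot\nabla\varphi_j=(\Delta_\Sigma+m+j(j+m-1))(h\varphi_j)$. Hence
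$$q(\nabla h\cdot\nabla\varphi,\varphi)=\sum_{j\ge0}\big((j+m)q_j-jq_{j+1}\big)\langle h\varphi_j,\varphi_{j+1}\rangle_{L^2}=0 .$$

\smallskip\noindent
{\bf The lower bound.} Define $\Phi_f(g)=(f\circ\Ad(g))|_\Sigma$ for $g\in K$. This map is $K_1$-equivariant. For an orthonormal basis $(Y_i)$ of $\mathfrak l\cap\mathfrak k$, we get
$$\sum_iq\big(\varrho(Y_i)\Phi_f\big)=q(-\Delta_\Sigma\Phi_f,\Phi_f)\ge m|\alpha|^2q(\Phi_f).$$
The proof of Proposition \ref{prop:max} now applies with $m|\alpha|^2$ in place of $\omega^2$.

It remains to see that $q(\Phi_f)\equiv0$ forces $f$ to be constant. In that case, $g\mapsto f(\Ad(g)\xi)$ is annihilated by $\varrho(Z)$ for $Z\in\mathfrak k_\alpha$. The same holds for $Z$ in $\mathfrak g_0\cap\mathfrak k$, or in $\mathfrak k_\beta$ with $\beta\ne\alpha$ simple, since these elements commute with $\xi$. The simple root spaces generate the positive ones, so an induction on the height shows that these subspaces generate $\mathfrak k$. Hence $f$ is constant. Applying the maximum principle to an eigenfunction, we get $\lambda(J)\ge m|\alpha|^2$.

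\smallskip\noindent
{\bf Optimality.} Choose $J_0\in\mathfrak a$ with $\alpha\cdot J_0=0$ and $\beta\cdot J_0>0$ for the other simple roots. A maximum point of $J_0\cdot x$ on $\X$ commutes with $J_0$, so it lies in $\mathfrak l\cap\mathfrak p$. It is therefore $K_1$-conjugate to $w\xi$ for some $w$ in the Weyl group. Now $\xi-w\xi$ is a nonnegative combination of simple roots. By maximality it is a multiple of $\alpha$, and so $w\xi\in\Sigma$. Thus the set of maximum points is $\Sigma$. For $J=tJ_0$ and $t\to\infty$, the $K_1$-invariant measure $\mu$ tends to the uniform measure on $\Sigma$. By \eqref{eq:driftgen}, the gradient of $f(x)=\alpha\cdot x$ is tangent to $\Sigma$. As in Section \ref{sec:sharp}, the Rayleigh quotient of $f$ tends to $m|\alpha|^2$.
\end{proof}

Case (G) corresponds to $\mathfrak g=\mathfrak{sl}_n(\R)$, with $m=1$ and $|\alpha|^2=4$. For $n\ge3$, Case (R) corresponds to $\mathfrak g=\mathfrak{so}(n,n)$, with $m=1$ and $|\alpha|^2=1$. This recovers the constants of Theorem \ref{thm:gap}.

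\end{document}
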